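# Compactly supported Lipschitz wavelets on doubling metric measure spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every metric space with a doubling measure has an orthonormal basis of Lipschitz wavelets with bounded supports. Consequently, every space of homogeneous type has an orthonormal basis of boundedly supported Hölder wavelets. This settles a problem of Auscher and Hytönen and two problems of Hytönen and Tapiola. The construction also shows that the Lipschitz-free space over any doubling metric space has a Schauder basis.

## 1. Introduction

Functions are real-valued, balls are closed, and measures are Borel. A metric space is *doubling* if there are $n_0,\nu$ such that every $r$-separated subset of a ball of radius $tr$, $t\ge1$, has at most $n_0t^\nu$ points. A measure is *doubling* if $0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty$ for all $x$ and $r>0$. A space carrying such a measure is doubling.

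### Previous results

Daubechies [Da] constructed regular, compactly supported orthonormal wavelets in Euclidean space. Auscher and Hytönen [AH] constructed orthonormal wavelets on every space of homogeneous type. Theirs have a small Hölder exponent and exponentially decaying tails, and they wrote: "The construction of *boundedly supported* wavelets in this generality remains an open problem."

In metric spaces, Hytönen and Tapiola [HT] reached every Hölder exponent $\eta<1$, still with tails. Items (3) and (4) of their Open Problem 6.14 ask for Lipschitz wavelets with exponential decay, and for Hölder wavelets with bounded supports. To my knowledge these remain the best results. Later work, such as [HLPW, HYZ], circumvents the tails.

### New results

We obtain Lipschitz regularity and bounded supports together.

**Theorem A.** *Let $\mu$ be a doubling measure on a metric space $X$. There are $\beta\in(0,1)$ and $C$, depending only on the doubling constant, points $y^k_\alpha$, and functions $\psi^k_\alpha$ ($k\in\mathbb Z$) with $\int\psi^k_\alpha\,d\mu=0$, such that:*

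1. *$\operatorname{supp}\psi^k_\alpha\subset B(y^k_\alpha,C\beta^k)$, and each ball of radius $\beta^k$ contains $y^k_\alpha$ for at most $C$ indices $\alpha$;*
2. *$\|\psi^k_\alpha\|_\infty+\beta^k\operatorname{Lip}\psi^k_\alpha\le C\mu(B(y^k_\alpha,\beta^k))^{-1/2}$;*
3. *the $\psi^k_\alpha$, together with $\mu(X)^{-1/2}$ if $\mu(X)<\infty$, form an orthonormal basis of $L^2(\mu)$.*

*Moreover, $(\psi^k_\alpha)_\alpha$ spans $H_{k+1}\ominus H_k$ for an increasing sequence of spaces $H_k$. Each $H_k$ has an orthonormal basis $(\varphi^k_i)$ satisfying 1 and 2, with $\sum_i\varphi^k_i\int\varphi^k_i\,d\mu=1$.*

**Corollary.** *Let $(X,d,\mu)$ be a space of homogeneous type and let $\eta>0$. The conclusion of Theorem A holds for some $\beta,C$, with $\beta^k\operatorname{Lip}$ replaced by $\beta^{k\eta}$ times the $\eta$-Hölder seminorm, if and only if $d^\eta$ is comparable to a metric.*

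By Macías and Segovia [MS], every quasi-metric has a positive power that is comparable to a metric. So the Corollary solves the problem of [AH] in full generality.

The main step involves no measure.

**Theorem B.** *Let $X$ be a complete doubling metric space. There are $\beta\in(0,1)$ and $C_0$, depending only on $n_0,\nu$, sets $S_k\subset S_{k+1}\subset X$ ($k\in\mathbb Z$), and functions $\phi^k_z$ ($z\in S_k$), such that:*

- *(a) $S_k$ is $\beta^k$-dense and $\beta^k/C_0$-separated;*
- *(b) $\phi^k_z=1_{\{z\}}$ on $S_k$, and $\sum_z\phi^k_z=1$;*
- *(c) $\operatorname{supp}\phi^k_z\subset B(z,C_0\beta^k)$ and $\|\phi^k_z\|_\infty+\beta^k\operatorname{Lip}\phi^k_z\le C_0$;*
- *(d) $\phi^k_z=\sum_{y\in S_{k+1}}\phi^k_z(y)\phi^{k+1}_y$.*

Unlike the splines of [AH, HT], these functions may change sign. I make no claim about nonnegative Lipschitz splines.

**Theorem C.** *The Lipschitz-free space $\mathcal F(X)$ over any doubling metric space, in particular over any subset of $\mathbb R^n$, has a Schauder basis.*

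These spaces were known to have the bounded approximation property [LP] and the $\pi$-property [AACD]. Bases were known in special cases, including $\mathbb R^n$ [HP] and its nets [HM]. Novotný [No, Open Problem 2] asked about the case of uniformly discrete subsets of the plane.

### Method

Our construction shares a perturbative idea with the reproducing formula of He, Yang and Zheng [HYZ], which builds on [HHL]. They keep a kernel of bounded support, separate scales to make its error small, and absorb the error by changing the function to which the kernel is applied. This avoids the tails that come from inverting the kernel.

In Section 2 we likewise keep the interpolation operators local and change each function until it can be reproduced exactly. At the Lipschitz endpoint small errors can accumulate. We prevent this with a nonlinear cutoff and a compactness count, the latter in the spirit of Cheeger's dimension bound [Ch].

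In Section 3 we stop a Neumann-type iteration after finitely many steps and compensate for its defect exactly, using functions of the next scale. Gaining orthogonality from finer functions is an idea of Donovan, Geronimo and Hardin [DGH].

## 2. Proof of Theorem B

Until §2.8, $X$ is finite.

We add functions to a space $V$ one at a time, coarse scales first. Each new function is adjusted at all finer scales, and the interpolation operators are then corrected to reproduce it. Replacing a function by its interpolant may greatly increase its Lipschitz constant, so we do this only where the function has become very flat modulo $V$. At a given place and scale, only boundedly many functions fail to flatten. These may receive extra interpolation nodes.

### 2.1 Notation and constants

Write $\|h\|_U=\sup_U|h|$. Let $[h]_U$ be the Lipschitz constant of $h|_U$, and put $[h]_{x,s}=[h]_{B(x,s)}$. When a scale $r$ is fixed, put $\|h\|^*_U=\|h\|_U+r[h]_U$. For $0<\theta\le1$,
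$$\|h\|^*_U\le \frac3\theta\sup_{x\in U}\|h\|^*_{B(x,\theta r)}.\tag{1}$$

The letter $C$ denotes constants depending only on $n_0,\nu$. Parameters are chosen in this order.

- Put $\epsilon=1/64$, $n_1=n_010^\nu$ and $c_0=\epsilon/(16n_1)$.
- Choose $D_1$ so that, among any $D_1+1$ functions that are $1$-Lipschitz on a ball of radius $4r$ and vanish at its centre, two differ by at most $\epsilon r/2$. Rounding values on an $\epsilon r/8$-net shows that $D_1$ depends only on $n_0,\nu$.
- Put $\bar\rho=4+20D_1$ and $R=\bar\rho+30$. Choose an integer $D\ge5+(1+D_1)n_0(3R)^\nu$, and put $\tau=1/(8D+8)$.
- A small $\kappa\in(0,1)$, depending only on $n_0,\nu$, is fixed in Lemma 2.
- Choose $1\le A_1\le A_2\le\cdots$ as follows. Take $A_1$ large. The symbol $K_m$ denotes constants of the form $CA_m^C$. Take $A_{m+1}\ge(1+K_m)/\epsilon$ for each of the finitely many $K_m$ below.
- Take $\delta>0$ small and an integer $M_0$ large in terms of all this, including $A_D$. Put $M=(D_1+1)(M_0+D)+2$ and $\beta=\delta^M$.

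**No $K_m$ depends on $\delta$, $M_0$ or $M$.**

Let $r_j=\delta^j$, and let $N_j\subset N_{j+1}$ be maximal $r_j$-separated sets. For $z\in N_j$, let $Q_z$ be its Voronoi cell, with ties broken arbitrarily. Put
$$B_z=B(z,4r_j),\qquad \chi_z=\min\{1,(2-8d(\cdot,Q_z)/r_j)_+\}.$$
Then $\chi_z$ is $8/r_j$-Lipschitz and equals $1$ within distance $r_j/8$ of $Q_z$. It vanishes outside $B(z,2r_j)$ and on $N_j\setminus\{z\}$.

### 2.2 A nonlinear cutoff

The following lemma replaces the product $\chi_zu$. Its point is that the error which survives at small scales is proportional to the fraction $\lambda$ of $u$ being removed.

**Lemma 1.** *Let $z\in N_j$ and $r=r_j$. Suppose $\|u\|_{B_z}\le tr$ and $[u]_{B_z}\le at$. There is a function $P=P_z(u,t)$ with these properties.*

*(i) $P$ lies between $0$ and $u$. It equals $0$ where $\chi_z=0$, and $u$ where $\chi_z=1$.*

*(ii) $[u-P]_U\le[u]_U+16t$ for every set $U$.*

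*(iii) For $x\in B(z,3r)$ there is $\lambda\in[0,1]$, equal to $1$ if $\chi_z(x)=1$, such that*
$$[P-\lambda u]_{x,s}\le16\lambda t+C(1+a)^2ts/r\qquad(s\le r).$$

*Proof.* If $t=0$, take $P=0$ and $\lambda=1$. Otherwise put $\sigma(s)=\min\{1,s_+\}$ and
$$\Psi(\xi,\zeta)=\int_0^\xi\sigma(|s|+2\zeta-1)\,ds.$$
The derivative $\Psi_\xi=\sigma(|\xi|+2\zeta-1)$ is Lipschitz with values in $[0,1]$. Also
$$|\Psi_\zeta|=2\big(\sigma(|\xi|+2\zeta-1)-\sigma(2\zeta-1)\big)\le2\Psi_\xi.$$
Set $P=tr\,\Psi(u/(tr),\chi_z)$ on $B_z$, and $P=0$ elsewhere. Then (i) holds.

For two points of $B_z$, the increments satisfy
$$\Delta P=\bar\Psi_\xi\,\Delta u+tr\,\bar\Psi_\zeta\,\Delta\chi_z,$$
where bars denote averages over a segment in the $(\xi,\zeta)$-plane. This gives (ii) for such pairs. If one point is outside $B_z$ and $\Delta P\ne0$, the points are at least $2r$ apart and $|\Delta P|\le tr$. So (ii) holds in general.

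For (iii), take $\lambda=\Psi_\xi(u(x)/(tr),\chi_z(x))$. For points of $B(x,s)\subset B_z$ we have $|\bar\Psi_\xi-\lambda|\le C(1+a)s/r$ and $|\bar\Psi_\zeta|\le2\bar\Psi_\xi$. Insert these bounds in the increment formula. ∎

### 2.3 The invariants

The construction consists of *runs*, each of which adds one function to a linear space $V$ containing the constants. Write $\operatorname{rk}U=\dim V|_U$.

At any time the generations $k\ge k_0$ are *open*. An open generation $k$ has a node set $S=S_k$, a linear operator $T=T_k$ on functions, and a radius function $\rho=\rho_k\ge3$. With $r=\beta^k=r_{kM}$, put
$$\Omega^a(x)=B\Big(x,\big(a+\max_{B(x,ar)}\rho\big)r\Big),\qquad\Omega(x)=\Omega^0(x).$$
Thus $\Omega^a(y)\subset\Omega^{a+b}(x)$ whenever $d(x,y)\le br$.

Each run will designate some points of $N_{kM+1}$ as *$k$-witnesses*. Let $\operatorname{wit}U$ be the number of completed runs that have a $k$-witness in $U$. We maintain the following for every open $k$.

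- **(I1)** $S$ is the union of $N_{kM}$ and one $r$-separated set of $k$-witnesses from each completed run. Also $\operatorname{wit}B(x,3Rr)\le D_1$ for all $x$.
- **(I2)** $Th$ depends only on $h|_S$ and equals $h$ on $S$. Also $Tv=v$ for $v\in V$.
- **(I3)** $\|Th\|^*_{B(x,\tau r)}\le A_{\operatorname{rk}\Omega(x)}\|h\|_{S\cap\Omega(x)}$ for all $h,x$.
- **(I4)** $\rho(x)\le3+8\tau\operatorname{rk}\Omega(x)+20\operatorname{wit}\Omega(x)$, and $\rho(x)\le\bar\rho$.

Initially, choose $k_0$ with $\beta^{k_0}>\operatorname{diam}X$, and let $V$ be the constants. Take $S_k=N_{kM}$, $\rho_k=3$ and $T_kh=\sum_zh(z)\chi_z/\sum_z\chi_z$. The invariants hold.

By the invariants, the restriction of $v\in V$ to $B(x,2Rr)$ is determined by its values at the at most $D$ nodes in $B(x,3Rr)$. Hence
$$\operatorname{rk}B(x,2R\beta^k)\le D\qquad(k\text{ open}).\tag2$$
For $a\le20$, $m=\operatorname{rk}\Omega^a(x)$ and $v\in V$, (1) and (I3) give
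$$\|Th\|^*_{B(x,ar)}\le CA_m\|h\|_{S\cap\Omega^a(x)},\qquad
\|h-Th\|^*_{B(x,ar)}\le CA_m\,r\,[h-v]_{\Omega^a(x)}.\tag3$$

### 2.4 A run

Fix $z_0\in S_{k_0}$. Put $j_0=k_0M+1$ and $f_{j_0}=T_{k_0}1_{\{z_0\}}$. We define $f_{j+1}$ from $f_j$ for $j\ge j_0$, keeping $V,S_k,T_k,\rho_k$ fixed. At step $j$, write $r=r_j$ and
$$\Lambda(y)=\min_{v\in V}[f_j-v]_{y,(\bar\rho+20)r}.$$

**Ordinary step ($M\nmid j$).** For $z\in N_j$, let
$$t_z=\min_{v\in V,\ v(z)=f_j(z)}\max\left\{\frac{\|f_j-v\|_{B_z}}r,\ \frac{[f_j-v]_{B_z}}{A_{\operatorname{rk}B_z}}\right\},$$
and let $v_z$ be a minimizer. Since $V$ contains the constants,
$$t_z\le4[f_j-v]_{B_z}\qquad(v\in V).\tag4$$
Call $z$ *flat* if $t_z\le\epsilon\Lambda(z)$. Set
$$f_{j+1}=f_j-c_0\sum_{z\text{ flat}}P_z(f_j-v_z,t_z).$$

**Main step ($j=kM$).** Use the objects of generation $k$, and put $u=f_j-Tf_j$.

Call $y\in X$ *credited* if, for at least $M_0$ indices $i$ with $j-M<i<j$, some flat $z\in N_i$ has $\chi_z=1$ on $B(y,r_i/16)$.

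For $y\in N_{j+1}$, put $m(y)=\operatorname{rk}\Omega^{10}(y)$ and
$$e(y)=\max\Big\{|u(y)|,\ \min_{v\in V}\|f_j-v\|_{S\cap\Omega^{10}(y)}\Big\}.$$
Call $y$ a *$k$-witness* if it is not credited and $e(y)>\kappa r\Lambda(y)/A_{m(y)}$.

Call $z\in N_j$ *passive* if $B(z,5r)$ contains no $k$-witness of this run. For passive $z$, put
$$t_z=\max\{\|u\|_{B_z}/r,\ \kappa[u]_{B_z}/A_{m(z)}\}.$$
Start with $u'=u$. Go through the passive points in increasing order of $t_z$, each time replacing $u'$ by $u'-P_z(u',t_z)$. Finally set $f_{j+1}=Tf_j+u'$.

Lemma 1 applies at each replacement. Indeed, when $z$ is reached, parts (i) and (ii) of that lemma give
$$\|u'\|_{B_z}\le t_zr,\qquad[u']_{B_z}\le(A_{m(z)}/\kappa+16n_1)t_z.\tag5$$

**The output.** Step $j$ does not change values on $N_j$. A main step also preserves values on $S$, where $u=0$, and at the witnesses. Since $X$ is finite, $f_j$ is eventually a fixed function $f$. At a main step we therefore have
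$$f=f_j\ \text{ on $S$ and at the witnesses};\qquad f_{j+1}=Tf\ \text{ where $\chi_z=1$ for a passive $z$}.\tag6$$

A witness $y$ has $\Lambda(y)>0$, since otherwise $e(y)=0$. It has a linear functional $c_y$, supported in $\Omega^{10}(y)$, such that
$$c_y(V)=0,\qquad c_y(f)=1,\qquad\|c_y\|_{\ell^1}\le K_{m(y)}/(r\Lambda(y)).\tag7$$
If $e(y)=|u(y)|$, call $y$ *of the first kind* and take $c_y(h)=(h-Th)(y)/u(y)$. Otherwise, Hahn–Banach gives such a $c_y$ supported in $S\cap\Omega^{10}(y)$.

### 2.5 A run preserves Lipschitz bounds

**Lemma 2.** *Consider step $j$, with $r=r_j$, and let $x\in X$, $v\in V$.*

*(a) Let $m\ge\operatorname{rk}B(x,10r)$ at an ordinary step, and $m\ge\operatorname{rk}\Omega^{10}(x)$ at a main step. Then*
$$\|f_{j+1}-f_j\|^*_{B(x,r)}\le K_m\,r\,[f_j-v]_{x,(\bar\rho+10)r}.$$

*(b) Suppose $\operatorname{rk}B(x,Rr)\le m\le D$ and $[f_j-v]_{x,Rr}\le L$. At a main step, suppose also that $B(x,10r)$ contains no credited point. Then there are $\lambda\in[0,1]$ and $w\in V$ with $[w]_{x,r}\le K_mL$ such that*
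$$[f_{j+1}-v-\lambda w-(1-\lambda)(f_j-v)]_{x,s}\le L\Big(\frac\lambda4+K_m\frac sr\Big)\qquad(s\le r).\tag8$$
*At an ordinary step, $\lambda\ge c_0$ if $\chi_z(x)=1$ for some flat $z$.*

*Proof.* Only the at most $n_1$ points $z\in N_j\cap B(x,3r)$ affect $B(x,r)$. All sums below are restricted to them.

(a) At an ordinary step, use (4) and Lemma 1(i),(ii). At a main step, Lemma 1(i),(ii) gives $\|u'-u\|^*_{B(x,r)}\le C\|u\|^*_{B(x,7r)}$. Now apply (3).

(b) *Ordinary step.* For flat $z$, let $\lambda_z$ come from Lemma 1(iii). Define
$$\lambda=c_0\sum\lambda_z,\qquad\lambda w=c_0\sum\lambda_z(v_z-v),$$
with $w=0$ if $\lambda=0$. Flatness gives $t_z\le\epsilon L$, so $[w]_{x,r}\le(A_m+1)L$. The function in (8) equals $-c_0\sum\big(P_z-\lambda_z(f_j-v_z)\big)$. Lemma 1(iii) proves (8), because $16\epsilon=1/4$.

*Main step.* If $B(x,3r)$ contains no passive point, take $\lambda=0$ and $w=0$. Otherwise, let $z$ be any passive point in it. By (3), $[u]_{z,10r}\le CA_{m(z)}L$.

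Every $y\in N_{j+1}\cap B(z,5r)$ is neither credited nor a witness. Hence $e(y)\le\kappa rL/A_{m(y)}$. Since $N_{j+1}$ is $\delta r$-dense,
$$\|u\|_{B_z}\le\kappa rL+CA_m\delta rL\le2\kappa rL.$$
Thus $t_z\le C\kappa L$ for all these $z$.

Fix one of them. The bound on $e(z)$, together with (3), gives $v'\in V$ with
$$[Tf_j-v']_{x,r}=[T(f_j-v')]_{x,r}\le C\kappa L.$$
Put $w=v'-v$. Then $w=(f_j-v)-u-(Tf_j-v')$, so $[w]_{x,r}\le K_mL$.

By (5) and Lemma 1(iii), the replacement at $z$ changes $u'$ into $(1-\lambda_z)u'+E_z$, where
$$[E_z]_{x,s}\le C\kappa\lambda_zL+K_mLs/r.$$
Define $\lambda$ by $1-\lambda=\prod(1-\lambda_z)$. Since each $\lambda_z\le\lambda$, the final $u'$ satisfies
$$[u'-(1-\lambda)u]_{x,s}\le C\kappa\lambda L+K_mLs/r.$$
The function in (8) equals $u'-(1-\lambda)u+\lambda(Tf_j-v')$. The constants multiplying $\kappa$ above do not depend on $\kappa$. So (8) holds once $\kappa$ is small enough. ∎

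**Lemma 3.** *Let $j\ge j_0$, $U\subset X$ and $U^+=\bigcup_{x\in U}B(x,Rr_j)$. Suppose $\operatorname{rk}U^+\le m\le D$ and $[f_j-v]_{U^+}\le L$, where $v\in V$. Then*
$$\|f-f_j\|_U\le K_mLr_j,\qquad[f-v]_U\le K_mL.$$

*Proof.* Fix $x\in U$, and let $K\ge1$ be the constant in Lemma 2. Starting with $v_j=v$ and $L_j=L$, we construct $v_i\in V$ and $L_i$ such that
$$[f_i-v_i]_{x,s}\le L_i\Big(1+\frac s{Rr_i}\Big)\qquad(s\le Rr_i).\tag9$$

If Lemma 2(b) applies at step $i$, use it with $v_i$ and $2L_i$. Put
$$v_{i+1}=v_i+\lambda w,\qquad L_{i+1}=(1-\lambda/2)L_i.$$
For $s\le Rr_{i+1}$, (8) and (9) give
$$[f_{i+1}-v_{i+1}]_{x,s}\le L_{i+1}+(1+2K)L_is/r_i.$$
This implies (9) for $i+1$, since $L_i\le2L_{i+1}$ and $2R(1+2K)\delta\le1$. Moreover,
$$[v_{i+1}-v_i]_{x,r_i}\le2K\lambda L_i=4K(L_i-L_{i+1}).\tag{10}$$

Otherwise call the step *lossy*. Put $v_{i+1}=v_i$ and $L_{i+1}=4KL_i$. Then (9) follows from Lemma 2(a).

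A lossy step is a main step with a credited point in $B(x,10r_i)$. So between two lossy steps there are at least $M_0$ ordinary steps with $\lambda\ge c_0$. We chose $M_0$ so large that $4K(1-c_0/2)^{M_0}\le1/2$. The values of $L_i$ just after successive lossy steps are therefore at most $4KL,\,2KL,\,KL,\dots$

It follows that $L_i\le4KL$ always, and that the sum of all decreases of $(L_i)$ is at most $9KL$. By (10), $[v_i-v]_{x,r_i}\le36K^2L$. Lemma 2(a), applied with $v_i$, now yields
$$[f_{i+1}-v]_{x,r_i}\le K_mL,\qquad|f(x)-f_i(x)|\le K_mLr_i\qquad(i\ge j,\ x\in U).\tag{11}$$

Let $x,y\in U$ be distinct. If $d(x,y)>r_j$, compare $f$ with $f_j$ at both points and use the hypothesis. Otherwise choose $i\ge j$ with $r_{i+1}<d(x,y)\le r_i$, and compare $f$ with $f_{i+1}$. In both cases (11) gives the Lipschitz bound. ∎

### 2.6 Few runs have witnesses in one place

**Lemma 4.** *Including the current run, at most $D_1$ runs have a $k$-witness in a given ball $B(x,3R\beta^k)$.*

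*Proof.* Suppose $D_1+1$ runs do. Generation $k-1$ was open during each of them. For $(k-1)M<j<kM$, let $z_j\in N_j$ be the point whose cell contains $x$.

Consider one of these runs, with witness $y$ in the ball. Then $\chi_{z_j}=1$ on $B(y,r_j/16)$. As $y$ is not credited, $z_j$ is flat for fewer than $M_0$ indices $j$. By (2), the inequality $\operatorname{rk}B(x,r_j)<\operatorname{rk}B(x,r_{j-1})$ holds for at most $D$ of these indices.

Since $M-1>(D_1+1)(M_0+D)$, there is one $j$ such that, in every one of these runs,
$$z=z_j\text{ is not flat},\qquad\operatorname{rk}B(x,r_j)=\operatorname{rk}B(x,r_{j-1}).$$
Write $r=r_j$. In each run $\Lambda=\Lambda(z)$ is positive, by (4). Choose $v$ attaining $\Lambda$, with $v(z)=f_j(z)$. The function $h=(f_j-v)/\Lambda$ is $1$-Lipschitz on $B_z$ and vanishes at $z$.

By the choice of $D_1$, two runs satisfy $\|h-\tilde h\|_{B_z}\le\epsilon r/2$. Here tildes mark the later run.

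In the earlier run, put $m=\operatorname{rk}B(x,r)$. By (4) and Lemma 1(i),
$$\|f_{j+1}-f_j\|_{B_z}\le4c_0n_1\Lambda r=\epsilon\Lambda r/4.$$
By Lemma 2(a) and (1), $[f_{j+1}-v]_{z,5r}\le K_m\Lambda$. Lemma 3 at index $j+1$ then gives
$$[f-v]_{B_z}\le K_m\Lambda,\qquad\|f-f_{j+1}\|_{B_z}\le K_m\delta\Lambda r\le\epsilon\Lambda r/4.$$
So $g=(f-v)/\Lambda$ belongs to $\tilde V$, vanishes at $z$, and satisfies
$$\|\tilde h-g\|_{B_z}\le\epsilon r,\qquad[\tilde h-g]_{B_z}\le1+K_m\le\epsilon A_{m+1}.$$

The functional (7) of the earlier witness is supported in $B(x,r)\subset B_z$. It annihilates $V$ but not $f$. Hence $\dim\tilde V|_{B_z}\ge m+1$. The competitor $\tilde v+\tilde\Lambda g$ now shows that $\tilde t_z\le\epsilon\tilde\Lambda$. Thus $z$ is flat in the later run, a contradiction. ∎

### 2.7 Restoring the invariants

Put $V'=V+\mathbb Rf$. Fix an open generation $k$, and write $j=kM$, $r=r_j$ and $g=f-Tf$. Let $Z$ be a maximal $r$-separated set of $k$-witnesses of this run. For $k=k_0$ there are none, and $Z=\varnothing$. Let $Z'$ be a maximal $\tau r$-separated subset of $\{x:d(x,Z)>7r\}$.

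**Away from the witnesses.** Let $p\in Z'$. Then $f_{j+1}=Tf$ on $B(p,r/8)$. For $k=k_0$ this is the definition of $f_{j_0}$. For $k>k_0$ it follows from (6), because the centre of the cell containing $p$ is passive.

Put
$$e_p=\min_{v\in V}\|f-v\|_{S\cap\Omega^{5\tau}(p)},\qquad m=\operatorname{rk}\Omega^{5\tau}(p).$$
For a minimizer $v$, (3) gives $[f_{j+1}-v]_{p,5\tau r}\le CA_me_p/r$. Since $R\delta\le\tau$, Lemma 3 at index $j+1$ gives
$$\|g\|^*_{B(p,4\tau r)}\le K_me_p.\tag{12}$$
If $e_p>0$, choose a functional $c_p$ supported in $S\cap\Omega^{5\tau}(p)$, of norm $1/e_p$, with $c_p(V)=0$ and $c_p(f)=1$. If $e_p=0$, put $c_p=0$. In that case $g=0$ on $B(p,4\tau r)$.

**Near a witness.** Let $y\in Z$, $d(x,y)\le9r$ and $m=\operatorname{rk}\Omega^{20}(x)$. Decompose
$$g=(f_j-Tf_j)+(f_{j+1}-f_j)+(f-f_{j+1}).$$
Apply (3), Lemma 2(a) and Lemma 3 to the three terms in turn, with $v$ attaining $\Lambda(y)$. This gives
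$$\|g\|^*_{B(x,\tau r)}\le K_mr\Lambda(y).\tag{13}$$

**The new operator.** Split $\{x:d(x,Z)\le7r\}$ into Voronoi cells $E_y$, $y\in Z$. For $p\in Z'$, put $E_p=B(p,\tau r)$. These sets cover $X$. Normalize the functions $(1-d(\cdot,E_q)/(\tau r))_+$ to obtain a partition of unity $(\theta_q)_{q\in Z\cup Z'}$. It has bounded overlap and Lipschitz constants at most $C/r$. Also $\theta_y(y)=1$ for $y\in Z$.

Let $S'$ consist of $S$ and the points of $Z$ of the first kind. Define
$$T'h=Th+\sum_{q\in Z\cup Z'}c_q(h)\,\theta_q\,g.$$
Then $T'h$ depends only on $h|_{S'}$, and $T'$ fixes both $V$ and $f$. It interpolates on $S$, because $g=0$ there. At $y\in Z$ of the first kind we have $g(y)=u(y)$, so $T'h(y)=h(y)$. This proves (I2). Lemma 4 gives (I1).

Define the new ball $\Omega'(x)$, and with it the radius $\rho'(x)$, by cases.

1. If $d(x,Z)\le9r$, take $\Omega'(x)=\Omega^{20}(x)$.
2. Otherwise, if $c_p\ne0$ for some $p\in Z'\cap B(x,3\tau r)$, take $\Omega'(x)=\Omega^{8\tau}(x)$.
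3. Otherwise, take $\Omega'(x)=\Omega(x)$.

In case 3, $T'h=Th$ on $B(x,\tau r)$. So (I3) and (I4) persist.

In cases 1 and 2, put $m=\dim V|_{\Omega'(x)}$. Every functional that contributes on $B(x,\tau r)$ is supported in $\Omega'(x)$. By (7), (12) and (13),
$$\|T'h\|^*_{B(x,\tau r)}\le K_m\|h\|_{S'\cap\Omega'(x)}.$$
The ball $\Omega'(x)$ supports a functional that annihilates $V$ but not $f$. Thus $\dim V'|_{\Omega'(x)}=m+1$. Since $K_m\le A_{m+1}$, (I3) follows.

Finally, $\rho'(x)=a+\rho(x')$ for some $x'$ with $\Omega(x')\subset\Omega'(x)$. In case 1, $a=20$, and the new witness count of $\Omega'(x)$ exceeds the old count of $\Omega(x')$. In case 2, $a=8\tau$, and the new rank of $\Omega'(x)$ exceeds the old rank of $\Omega(x')$. This proves the first inequality in (I4).

Since $\rho'\le R$, the new rank is at most $D+1$ by (2), and the new witness count is at most $D_1$. Hence $\rho'\le3+8\tau(D+1)+20D_1=\bar\rho$. All invariants are restored.

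### 2.8 Conclusion

Perform one run for each $z_0\in S_{k_0}$. These runs do not change $S_{k_0}$, and their outputs restrict to the functions $1_{\{z_0\}}$ on it. By (I2), $V$ is then exactly the range of $T_{k_0}$. Define $\phi^{k_0}_z=T_{k_0}1_{\{z\}}$, close generation $k_0$, and continue with $k_0+1$. For generations coarser than the initial one, use the single initial node and the function $1$.

Properties (b) and (c) follow from (I2)–(I4) and (2). Property (d) holds because $\phi^k_z\in V$ is reproduced by $T_{k+1}$. The inclusions $N_{kM}\subset S_k\subset N_{kM+1}\subset S_{k+1}$ give density and nesting. Separation follows from (b) and (c).

Now let $X$ be complete and doubling, so that its balls are compact. Apply the finite case to increasing finite sets $X_n$ with dense union. Extend all functions to $X$ with the same supremum and Lipschitz bounds, by McShane's theorem and truncation.

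In each generation, enumerate the nodes by increasing distance from a fixed point. Pass to a diagonal subsequence along which each numbered node converges, escapes to infinity, or is absent. By Arzelà–Ascoli we may assume that the functions of the convergent nodes converge locally uniformly.

Uniform separation bounds the number of terms in the sums (b) and (d) on each bounded set. So (a)–(d) pass to the limit on $\bigcup X_n$, and then to $X$ by continuity. ∎

## 3. Proof of Theorem A

Passing to the completion, we may assume that $X$ is complete. Take the system of Theorem B. By keeping only every $p$-th generation, we can make $\beta$ as small as we wish without changing $C_0$. In this section the constants $C,c$ are independent of $\beta$.

Let $V_k$ be the closed span of the $\phi^k_z$ in $L^2(\mu)$, and let $T_kh=\sum_zh(z)\phi^k_z$. We have
$$c\sum_za_z^2\,\mu(B(z,\beta^k))\le\Big\|\sum_za_z\phi^k_z\Big\|_2^2\le C\sum_za_z^2\,\mu(B(z,\beta^k)).\tag{14}$$
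The upper bound follows from bounded overlap. For the lower bound, let $v$ be a finite sum of this form. On $B(z,\theta\beta^k)$ we have $|v-a_z|\le C\theta\max|a_{z'}|$, the maximum being over nodes within $C\beta^k$ of $z$. Square, average over that ball, multiply by $\mu(B(z,\beta^k))$, and sum over $z$. For a small fixed $\theta$ the error term is absorbed.

Fix a large integer $n$, depending only on $C_0$ and the doubling constant. A *$k$-system* with constant $\Gamma\ge1$ is an orthonormal family $(\varphi_i)$ with centres $x_i$ such that:

- $\operatorname{supp}\varphi_i\subset B(x_i,10\beta^k)$, and each ball of radius $\beta^k$ contains $x_i$ for at most $n$ indices $i$;
- $\|\varphi_i\|_\infty+\beta^k\operatorname{Lip}\varphi_i\le\Gamma\mu(B(x_i,\beta^k))^{-1/2}$;
- its closed span contains $V_k$.

Expansions in such a family are locally finite, so all elements of its closed span are continuous.

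**Proposition 5.** *There is $N$ such that the following holds for all small $\beta$, with $\Gamma=\beta^{-N-1}$. Given a $(k+1)$-system with span $H'$, there is a $k$-system with span $H\subset H'$. Moreover, $H'\ominus H$ has an orthonormal basis satisfying conditions 1 and 2 of Theorem A, with a constant that may depend on $\beta$.*

*Proof.* Rescale so that $\beta^k=1$. Denote the given system by $(\varphi'_i)$, and write $\phi_y=\phi^{k+1}_y$. By doubling, there is $N$ such that every $h\in H'$ supported in a ball $B(x,30)$ satisfies
$$\|h\|_\infty+\operatorname{Lip}h\le C\Gamma\beta^{-N}\mu(B(x,1))^{-1/2}\|h\|_2.\tag{15}$$
By (14), the factor $\Gamma$ can be omitted if $h\in V_{k+1}$.

**Step 1: blocks.** Put two points in the same *component* if they are joined by a finite chain with steps at most $(10+C_0)\beta$. Each $\varphi'_i$ and each $\phi_y$ is supported in the component of its centre. Let $Y$ be the union of the components of diameter greater than $1$.

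Partition $Y$ into the Voronoi cells $Q$ of a maximal $1$-separated set $\{x_Q\}\subset Y$. Then $Y\cap B(x_Q,1/3)\subset Q\subset B(x_Q,1)$. Using a maximal $1$-separated subset of $X\setminus Y$, group the remaining components into sets $Q\subset B(x_Q,2)$. Call all these sets *blocks*.

Let $H_Q$ be the span of the $\varphi'_i$ centred in $Q$, and let $\pi_Q$ be the orthogonal projection onto it. Put
$$E_Q=\pi_QV_k,\qquad E=\bigoplus_QE_Q\supset V_k.$$
Then $\dim E_Q\le C$, independently of $n$. For $Q\subset X\setminus Y$, the operator $\pi_Q$ acts on $H'$ as multiplication by $1_Q$. So $E_Q\subset V_{k+1}$ for these blocks.

For $Q\subset Y$ we have
$$\dim(H_Q\cap V_{k+1})\ge c/\beta.\tag{16}$$
Indeed, some chain starting at $x_Q$ leaves $B(x_Q,1/4)$. Before leaving, it passes within distance $\beta$ of at least $c/\beta$ distinct nodes $y\in S_{k+1}$. For each of them, $\phi_y\in H_Q$.

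The spaces $H'$, $V_{k+1}$ and $E$ split into parts supported in $Y$ and in $X\setminus Y$. In Steps 2–4 we work with the parts supported in $Y$ and keep the same names. Our aim is a local isometry that moves $E$ very close to $V_{k+1}$ and fixes $E\cap V_{k+1}$.

**Step 2: a local approximate projection.** Let $\Pi$ be the orthogonal projection of $H'$ onto $V_{k+1}$. The interpolation operator $T=T_{k+1}$ also projects $H'$ onto $V_{k+1}$, and $\|T\|\le C\Gamma$. By (14), a suitable constant multiple $G$ of
$$\sum_y\mu(B(y,\beta))^{-1}\langle\cdot,\phi_y\rangle\phi_y$$
satisfies $c\Pi\le G\le\Pi$. Put $b=\lceil\beta^{-1/3}\rceil$ and
$$F=(I-G)^b(I-T)=(I-\Pi)+(I-G)^b\Pi(I-T).$$
The last term vanishes on $V_{k+1}$ and takes values in $V_{k+1}$. Its norm is at most $C\Gamma(1-c)^b\le1$. Hence
$$I-\Pi\le F^*F\le2(I-\Pi).$$

Write $Q\sim Q'$ if $d(x_Q,x_{Q'})\le3$. Let $n_Q$ be the number of $Q'\sim Q$, and fix a constant $\gamma\in(0,1/2]$ with $\gamma n_Q\le1$ for all $Q$. Put $A=I-\gamma F^*F$. Then $A$ fixes $V_{k+1}$, and
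$$\|A^b-\Pi\|\le(1-\gamma)^b.\tag{17}$$
In the basis $(\varphi'_i)$, the matrices of $T$ and $G$ connect only centres at distance at most $C\beta$. So those of $A^b$ and of $FA^l$, $0\le l<b$, connect only centres at distance at most $Cb^2\beta\le1/10$.

**Step 3: the lost norm is a sum of local squares.** For $g\in H'$, write $g_Q=\pi_Qg$ and define
$$q_Q(g)=\|g_Q\|^2+\sum_{Q'\sim Q}\Big(\frac{\|g_{Q'}\|^2}{n_{Q'}}-\gamma\langle F^*g_Q,F^*g_{Q'}\rangle\Big).$$
This quadratic form is nonnegative, because $|\langle F^*g_Q,F^*g_{Q'}\rangle|\le\|g_Q\|^2+\|g_{Q'}\|^2$. That inner product vanishes unless $Q\sim Q'$. Therefore $\sum_Qq_Q(g)=2\|g\|^2-\gamma\|F^*g\|^2$, which gives
$$\|h\|^2-\|Ah\|^2=\gamma\sum_Qq_Q(Fh).$$
Telescoping yields
$$\|h\|^2=\|A^bh\|^2+\sum_Qp_Q(h),\qquad p_Q(h)=\gamma\sum_{l=0}^{b-1}q_Q(FA^lh).\tag{18}$$
Each $p_Q$ is a nonnegative quadratic form that vanishes on $V_{k+1}$. It depends only on the $\pi_{Q'}h$ with $d(x_Q,x_{Q'})\le6$. Its restriction to $E$ thus has rank at most $C$.

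**Step 4: restoring the norm.** The space $\pi_QA^bE$ has dimension at most $C$. So by (16), for small $\beta$, there are linear maps
$$W_Q:E\to H_Q\cap V_{k+1}\cap(A^bE)^\perp,\qquad\|W_Qe\|^2=p_Q(e).$$
By (18), $J=A^b+\sum_QW_Q$ is an isometry on $E$. It fixes $E\cap V_{k+1}$.

**Step 5: the $k$-system.** Return to all of $X$, and extend $J$ by the identity on the blocks outside $Y$. Put $H=JE$. Since $J$ fixes $E\cap V_{k+1}$, we have $V_k\subset H$.

Choose orthonormal bases $(e_i)$ of the spaces $E_Q$. Put $\varphi_i=Je_i$, with centre $x_Q$. These functions are supported in $B(x_Q,10)$. The bound on the number of centres holds if $n$ was chosen large enough.

For $\varphi=Je_i$, (17) gives
$$\|\varphi-T\varphi\|_2=\|(I-T)(A^b-\Pi)e_i\|_2\le C\Gamma(1-\gamma)^b\le1$$
on blocks in $Y$. On the other blocks $\varphi=T\varphi$. Apply (15) to $\varphi-T\varphi$, and its version without $\Gamma$ to $T\varphi$. We obtain
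$$\mu(B(x_Q,1))^{1/2}\big(\|\varphi\|_\infty+\operatorname{Lip}\varphi\big)\le C\beta^{-N}\big(1+\Gamma^2(1-\gamma)^b\big)\le\Gamma$$
for small $\beta$. So $(\varphi_i)$ is a $k$-system with the same constant $\Gamma$.

**Step 6: the wavelets.** For each block $Q\subset Y$, choose orthonormal vectors $w_i\in H_Q\cap H^\perp$, one for each $e_i\in E_Q$. This is possible by (16), since $\dim\pi_QH\le C$. For the other blocks put $w_i=\varphi_i$. Let $W$ be the closed span of all the $w_i$. The operator
$$U=I-\sum_i\langle\cdot,\varphi_i-w_i\rangle(\varphi_i-w_i)$$
is an orthogonal reflection of $H'$ that exchanges $w_i$ and $\varphi_i$. So it maps $H'\ominus W$ onto $H'\ominus H$.

The space $H'\ominus W$ has an orthonormal basis in which each vector lies in a single $H_Q$. The image of such a vector under $U$ is supported in $B(x_Q,25)$. These images form the required basis, by (15) and the bound $\dim H_Q\le C\beta^{-\nu}$. ∎

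**Completion of the proof.** To start the induction we discretize. Let $\pi_l:X\to S_l$ be a Borel nearest-point map, and let $\mu_l$ be the image of $\mu$ under it. For $z\in S_l$, the measure $\mu_l(B(z,t))$ is comparable to $\mu(B(z,t+\beta^l))$. Hence the $\mu_l$ are uniformly doubling.

On $S_l$, the restrictions of the $\phi^k_z$ retain properties (a)–(d) up to generation $l$. The normalized point indicators form an $l$-system. Apply Proposition 5 on $(S_l,\mu_l)$ for $k=l-1,l-2,\dots$ This gives families $(\varphi^k_i)$ and $(\psi^k_\alpha)$, with bounds independent of $k$ and $l$.

Extend these functions to $X$, and let $l\to\infty$ along a diagonal subsequence as in §2.8. Inner products converge, because $\pi_l$ tends uniformly to the identity. So orthonormality is preserved. The following expansions have boundedly many terms and are also preserved:

- that of each $\phi^k_z$ in the $\varphi^k_i$;
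- that of each $\varphi^k_i$ and each $\psi^k_\alpha$ in the $\varphi^{k+1}_{i'}$;
- that of each $\varphi^{k+1}_{i'}$ in the $\varphi^k_i$ and $\psi^k_\alpha$.

Thus the closed spans $H_k$ of the limit families $(\varphi^k_i)$ satisfy $V_k\subset H_k\subset H_{k+1}$. Also $(\psi^k_\alpha)_\alpha$ is an orthonormal basis of $H_{k+1}\ominus H_k$. The identity $\sum_z\phi^k_z=1$ gives both $\int\psi^k_\alpha\,d\mu=0$ and $\sum_i\varphi^k_i\int\varphi^k_i\,d\mu=1$.

If $h$ is Lipschitz with bounded support, then $T_kh\to h$ in $L^2$ as $k\to\infty$. So $\bigcup H_k$ is dense. If $h\in H_k$ and $d(x,y)\le\beta^k$, then
$$|h(x)-h(y)|\le C\Gamma\|h\|_2\,\mu(B(x,\beta^k))^{-1/2}\beta^{-k}d(x,y).$$
Letting $k\to-\infty$ shows that $\bigcap H_k$ consists of constants. This proves Theorem A. ∎

## 4. Consequences

**Proof of the Corollary.** If $d^\eta$ is comparable to a metric, then $\mu$ is doubling for that metric, and Theorem A applies.

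Conversely, suppose the systems exist. Put $P_k(x,y)=\sum_i\varphi^k_i(x)\varphi^k_i(y)$ and
$$\varrho(x,x')=\sup_k\beta^{k\eta}\|P_k(x,\cdot)-P_k(x',\cdot)\|_{L^1}.$$
This is symmetric and satisfies the triangle inequality. The Hölder bounds give $\varrho\le Cd^\eta$. Each $P_k(x,\cdot)$ has integral $1$ and is supported in $B(x,C\beta^k)$. For $x\ne x'$, choose $\beta^k$ comparable to $d(x,x')$ but small enough that the two supports are disjoint. This gives $\varrho\ge cd^\eta$. ∎

**Proof of Theorem C.** The space $\mathcal F(X)$ is the completion of the finitely supported signed measures of total mass zero, under the norm $\|m\|=\sup\{m(f):\operatorname{Lip}f\le1\}$. It is unchanged by completing $X$, so Theorem B applies.

For $z\in S_{k+1}\setminus S_k$, define
$$m_{k,z}(f)=f(z)-T_kf(z),\qquad g_{k,z}=\phi^{k+1}_z.$$
By (b) and (d), $m_{k,z}\in\mathcal F(X)$, the two families are biorthogonal, and
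$$T_{k+1}f-T_kf=\sum_zm_{k,z}(f)\,g_{k,z}.\tag{19}$$

Let $\operatorname{Lip}f\le1$. Properties (a)–(c) give $\|f-T_kf\|_\infty\le C\beta^k$ and $\operatorname{Lip}T_kf\le C$. Hence any subsum of (19) has supremum at most $C\beta^k$ and Lipschitz constant at most $C$.

Fix $o\in X$ and put $C_1=C_0+1$. Consider the finite index sets
$$I(t;a,b)=\{(k,z):a\le k\le b,\ d(z,o)\le t+2C_1\beta^k\}.$$
We claim that the sum of $m_{k,z}(f)g_{k,z}$ over any such set is $C$-Lipschitz.

Fix $x\ne y$. The generations with $\beta^k\le d(x,y)$ contribute at most $Cd(x,y)$ in total. For the other generations, only nodes within $C_1\beta^k$ of $x$ matter. Put $s=d(x,o)-t$. All these nodes are included if $s\le C_1\beta^k$, and none is included if $s>3C_1\beta^k$. The generations of the first type form an interval, over which (19) telescopes. Only boundedly many generations are of neither type. This proves the claim.

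The sets $I_n=I(n;-n,n)$ increase and exhaust all indices. Enumerate $I_0$, and then each $I_{n+1}\setminus I_n$ in increasing order of $k$. Every initial segment is a disjoint union of at most two sets $I(t;a,b)$ and part of one generation. By the claim and duality, the partial sums of $m\mapsto\sum m(g_{k,z})m_{k,z}$ are uniformly bounded on $\mathcal F(X)$. Thus $(m_{k,z})$ is a basic sequence.

Suppose a Lipschitz function $f$ is annihilated by all the $m_{k,z}$. By (19), $T_kf$ is independent of $k$, so it equals $f$. The space of such functions has dimension at most $C$ on every ball $B(o,\beta^k)$, and therefore on $X$. So the closed span of the $m_{k,z}$ has finite codimension. Adding finitely many vectors gives a Schauder basis. ∎
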